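\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ri}{\mathcal{R}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[Two-dimensional magnetic Schr\"odinger operators]
{Reduction to one bound state for two-dimensional magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


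\begin{abstract}
We prove that an attractive potential in the plane can be cut into disjoint pieces so that, for every magnetic field, the $j$-th binding energy is at most an absolute constant times the ground state binding energy of the $j$-th piece alone, without field. Nothing is lost in the coupling constant or in the index $j$. Hence every integral bound on the lowest eigenvalue extends to all eigenvalues and all magnetic fields. In particular, the two-dimensional Lieb--Thirring constant of order $\gamma$, with or without magnetic field, exceeds the one-bound-state constant at most by a factor $C^\gamma$. This proves the Lieb--Thirring conjecture asymptotically at the endpoint $\gamma\to0$ and identifies the blow-up of the sharp constant as $1/(4\pi e\gamma)$. We also obtain logarithmic Lieb--Thirring and Cwikel--Lieb--Rozenblum bounds with optimal leading constants.
\end{abstract}

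\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Introduction}

A particle in the plane, subject to a magnetic field $B=\operatorname{curl}A$ and to an attractive potential $-V\le0$, is described by the operator
\[
H_A-V=(i\nabla+A)^2-V\qquad\text{in }L^2(\R^2).
\]
We are interested in its negative eigenvalues $-E_1\le -E_2\le\dots$. In dimensions $d\ge3$ their number obeys the Cwikel--Lieb--Rozenblum (CLR) inequality, see \cite{flw}. In the plane this inequality is false, since for $A=0$ every non-trivial $V\ge0$ binds. Kova\v{r}\'{\i}k \cite{ko} showed that a non-zero magnetic field restores it in a weighted form. The Aharonov--Bohm field had been treated in \cite{bel}, and further bounds were obtained in \cite{bk}. For the non-magnetic problem see \cite{so,sh,gn}.

In all these estimates $V$ is multiplied by a constant. For weakly bound states this is a severe loss. A circular well of depth one and small area $m$ has binding energy of order $m^{-1}e^{-4\pi/m}$, so multiplying $V$ by any fixed number larger than one changes this energy by an unbounded factor.

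The same states govern the Lieb--Thirring inequality
\begin{equation}\label{lt}
\sum_j E_j^\gamma\ \le\ L\int_{\R^2}V(x)^{1+\gamma}\,dx,\qquad\gamma>0,
\end{equation}
near its forbidden endpoint $\gamma=0$. Let $L_\gamma$ be the best constant in \eqref{lt} for $A=0$, and let $L_\gamma^{\rm mag}$ be the best constant valid for all $A$. Let $L^{(1)}_\gamma$ be the best constant when only $E_1$ is kept on the left, which is Keller's problem \cite{ke}. Clearly $L^{(1)}_\gamma\le L_\gamma\le L^{\rm mag}_\gamma$. The conjecture of Lieb and Thirring \cite{lt} predicts that
\begin{equation}\label{conj}
L_\gamma=L^{(1)}_\gamma\qquad\text{for }0<\gamma\le1.
\end{equation}
This equality fails for $\gamma>1$ \cite{fgl}, and for $\gamma\ge3/2$ the sharp constant is the semiclassical one \cite{lw}. The one-dimensional conjecture was proved at its endpoint in \cite{hlt}, and in the remaining cases very recently \cite{rs,oa}. In the plane, to our knowledge, \eqref{conj} is open for every $\gamma$, and it was not known whether $L_\gamma/L_\gamma^{(1)}\to1$ as $\gamma\to0$. It is also open whether magnetic fields change the sharp constant, see \cite{fr}. The blow-up of $L^{(1)}_\gamma$ itself was recently studied by Baur \cite{ba}.

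Our aim is to reduce the whole negative spectrum of $H_A-V$ to non-magnetic problems with one bound state, \emph{without changing the coupling constant}. Writing $\E(W)$ for the ground state binding energy of $-\Delta-W$, we show in Theorem \ref{main} that there are disjoint sets $S_1,S_2,\dots$ such that
\[
E_j\ \le\ C_0\,\E(V\id_{S_j})\qquad\text{for all }j,
\]
with an absolute constant $C_0$. It follows that $L^{\rm mag}_\gamma\le C_0^\gamma L^{(1)}_\gamma$. Thus the three constants blow up as $\gamma\to0$, while their differences stay bounded. We stress that we do not prove the equality \eqref{conj} for any fixed $\gamma$.

The idea of cutting a potential into pieces which carry a bounded number of states each goes back to Rozenblum \cite{ro}. It was used in the plane in \cite{so,gn}, and at the endpoint in dimension one by Weidl \cite{we}. These arguments rely on Neumann bracketing or on coverings, which cost a factor in the coupling. We replace them by a gluing of the logarithmic derivatives of local ground states, in the spirit of the Allegretto--Piepenbrink method. The gluing errors are small because positive supersolutions in the plane are nearly constant on small squares. They are absorbed by the square which is usually discarded in the ground state representation, at the price of exactly one linear constraint per piece.

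%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Preliminaries and notation}

Throughout, $A\in L^2_{loc}(\R^2,\R^2)$ and $0\le V\in L^p(\R^2)$ for some $1<p<\infty$. We write $\nabla_A=\nabla-iA$. The operator $H_A-V$ is defined by the closure of the form
\[
q[u]=\int_{\R^2}\big(|\nabla_Au|^2-V|u|^2\big)\,dx,\qquad u\in C_0^\infty(\R^2).
\]
By the variational principle, the moduli of its negative eigenvalues, completed by zeros if necessary, are
\begin{equation}\label{minmax}
E_j=E_j(A,V)=\sup_{\substack{F\subset C_0^\infty\\ \dim F=j}}\ \min_{u\in F,\ \|u\|_2=1}\big(-q[u]\big)_+ .
\end{equation}
The number of negative eigenvalues is denoted by $N(H_A-V,0)$. We put $\E(W)=E_1(0,W)$. This quantity is monotone in $W$, and by definition of $L^{(1)}_\gamma$, which is finite,
\begin{equation}\label{keller}
\E(W)^\gamma\le L^{(1)}_\gamma\int_{\R^2}W^{1+\gamma}\,dx .
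\end{equation}
We recall that if $0\le W\in L^p(\R^2)$ and $W\ne0$, then $\E(W)>0$ and $-\Delta-W$ has a bounded, continuous, strictly positive ground state.

The mean value of $f$ over a set $G$ is denoted by $\av{f}{G}$. Squares have sides parallel to the axes. The side length of a square $Q$ is $t_Q$, and $\lambda Q$ is the concentric square with side $\lambda t_Q$. The letter $c$ stands for positive absolute constants which may change from line to line.

The Sobolev--Poincar\'e inequality and the diamagnetic inequality $|\nabla|u||\le|\nabla_Au|$, see \cite{ll}, give
\begin{equation}\label{sp}
\big\langle\,\big||u|-\av{|u|}{R}\big|^4\,\big\rangle_R^{1/4}\ \le\ c_0\,t_R\,\av{|\nabla_Au|^{4/3}}{R}^{3/4}
\end{equation}
for every square $R$ and every $u\in C^\infty(\overline R)$, with an absolute constant $c_0$. Finally, $M$ is the uncentered Hardy--Littlewood maximal operator over squares. It is bounded on $L^s(\R^2)$ for every $s>1$.

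%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Main Results}

\subsection{Reduction to one bound state}

\begin{theorem}\label{main}
There exists an absolute constant $C_0$ with the following property. For every $0\le V\in L^p(\R^2)$, $1<p<\infty$, there are pairwise disjoint measurable sets $S_1,S_2,\ldots\subset\R^2$ such that
\begin{equation}\label{eq-main}
E_j(A,V)\ \le\ C_0\,\E(V\id_{S_j})\qquad\text{for all } j\ge1\ \text{ and all } A\in L^2_{loc}(\R^2,\R^2).
\end{equation}
\end{theorem}

Some of the sets $S_j$ may be empty. For compactly supported potentials the same construction controls the total number of negative eigenvalues.

\begin{theorem}\label{zero}
Assume in addition that $V$ vanishes outside a square of side $R$. Then the sets in Theorem \ref{main} can be chosen so that, for all $A$,
\begin{equation}\label{eq-zero}
N(H_A-V,0)\ \le\ 1+\#\big\{j:\ C_0\,\E(V\id_{S_j})\ge R^{-2}\big\}.
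\end{equation}
\end{theorem}

Since the sets $S_j$ are disjoint, bounds on the ground state can simply be added up.

\begin{corollary}\label{transfer}
Let $f:[0,\infty)\to[0,\infty)$ be non-decreasing, and let $\Phi:\R^2\times[0,\infty)\to[0,\infty]$ be a Borel function with $\Phi(x,0)=0$. Suppose that
\[
f(\E(W))\le\int_{\R^2}\Phi(x,W(x))\,dx\qquad\text{for all }0\le W\le V.
\]
Then for every $A$, with the same function $\Phi$,
\[
\sum_j f\big(E_j(A,V)/C_0\big)\ \le\ \int_{\R^2}\Phi(x,V(x))\,dx .
\]
\end{corollary}

\subsection{Lieb--Thirring inequalities}

\begin{theorem}\label{thm-lt}
For every $\gamma>0$,
\begin{equation}\label{eq-lt}
L^{(1)}_\gamma\ \le\ L_\gamma\ \le\ L^{\rm mag}_\gamma\ \le\ C_0^{\,\gamma}\,L^{(1)}_\gamma .
\end{equation}
In particular $L^{\rm mag}_\gamma-L^{(1)}_\gamma$ is bounded as $\gamma\to0$, and
\begin{equation}\label{eq-limit}
\lim_{\gamma\to0}\gamma\,L_\gamma=\lim_{\gamma\to0}\gamma\,L^{\rm mag}_\gamma=\frac1{4\pi e}.
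\end{equation}
\end{theorem}

\subsection{Bounded potentials}
Here we normalize $V$ by $0\le V\le1$. The general bounded case follows by scaling.

\begin{theorem}\label{thm-log}
There exists an absolute constant $C\ge e$ such that the following holds for all $A$ and all $V\in L^1(\R^2)$ with $0\le V\le1$ and $m:=\int V>0$. Put
\[
\Lambda(E)=\log(C/E)+\log\log(C/E),\qquad 0<E\le1.
\]
\begin{itemize}
\item[(i)] For every $j\ge m$ we have $\ \displaystyle E_j\le C\,\frac jm\,e^{-4\pi j/m}$.
\item[(ii)] We have $\ \displaystyle\sum_{j:\,E_j>0}\frac1{\Lambda(E_j)}\le\frac1{4\pi}\int_{\R^2}V\,dx$.
\item[(iii)] If $V$ vanishes outside a square of side $R\ge1$, then
\[
N(H_A-V,0)\le1+\frac{\Lambda(R^{-2})}{4\pi}\int_{\R^2}V\,dx .
\]
\end{itemize}
\end{theorem}

\begin{proposition}\label{sharp}
Already for $A=0$, the bound {\rm (i)} is attained up to an absolute factor for every $j$ and $m$ with $j\ge m$. The constant $1/4\pi$ cannot be decreased in {\rm (ii)} or in {\rm (iii)}. In {\rm (ii)} the term $\log\log(C/E)$ cannot be multiplied by any number smaller than one, whatever the value of $C$.
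\end{proposition}

Inequalities of type (ii), with non-optimal constants and without magnetic field, were introduced by Kova\v{r}\'{\i}k, Vugalter and Weidl \cite{kvw}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Discussion}

\begin{remark}
Inequality \eqref{eq-main} is false with $C_0=1$. Indeed, take $A=0$ and a potential with $E_2>0$. The set $S_2$ must then carry a part of $V$, and hence $\E(V\id_{S_1})<E_1$. So \eqref{conj} cannot be proved eigenvalue by eigenvalue in this way. Our value of $C_0$ is very large, and for $\gamma$ of order one \eqref{eq-lt} is weaker than the known numerical bounds.
\end{remark}

\begin{remark}
The heat kernel method of Lieb \cite{li}, on which the bounds for general fields in \cite{ko} are based, gives
\[
L^{\rm mag}_\gamma\le\frac{\Gamma(1+\gamma)\,a^{-\gamma}}{4\pi\gamma\,F(a)},\qquad F(a)=\int_a^\infty(s-a)\,e^{-s}\,\frac{ds}s,\qquad a>0.
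\]
After optimizing in $a$ this is $(1+o(1))/(4\pi\gamma)$, which misses \eqref{eq-limit} by the factor $e$. The reason is that a trace counts a weakly bound state at many energies, including those at which it is not present. In Theorem \ref{main} each piece of the potential is used only once.
\end{remark}

\begin{remark}
No assumption on the magnetic field is needed, and the sets $S_j$ do not depend on it. The field enters the proof only through the linear constraints of Lemma \ref{poincare}. On the other hand, \eqref{eq-main} is only an upper bound. It does not detect the lowering of the binding energies by a given field, which is responsible for the absence of the additive constant in the bounds of \cite{ko}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Partition of the potential}\label{sect-partition}

\subsection{The stopping procedure}
For $k\in\Z$ let $t_k=8^k$, and let $\D_k$ be the family of squares $t_k(n+[0,1)^2)$, $n\in\Z^2$. We call $k$ their generation. For $Q\in\D_k$ and odd $\lambda$ we take $\lambda Q$ half-open, so that it is a union of $\lambda^2$ squares of $\D_k$. Let $\delta\in(0,1/2)$. It will be fixed as a small absolute constant in Proposition \ref{key}.

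We construct increasing sets $\Omega_k$ and write $W_k=V\id_{\R^2\setminus\Omega_k}$. Choose $k_0$ with $\E(V)<\delta\,t_{k_0}^{-2}$ and put $\Omega_k=\emptyset$ for $k\le k_0$. Given $\Omega_{k-1}$, call $Q\in\D_k$ \emph{heavy} if
\[
\E(W_{k-1}\id_{3Q})\ge\delta\,t_k^{-2}.
\]
By \eqref{keller} with $\gamma=p-1$, there are finitely many heavy squares in $\D_k$. Let $\M_k$ be a maximal family of heavy squares $P\in\D_k$ for which the squares $3P$ are pairwise disjoint. Its members are called \emph{marked}. Let $\F_k$ consist of those $Q\in\D_k$ which are not contained in $\Omega_{k-1}$ and satisfy at least one of the following conditions:
\begin{itemize}
\item[(a)] $Q\subset7P$ for some $P\in\M_k$;
\item[(b)] $|Q\cap\Omega_{k-1}|\ge\frac12|Q|$.
\end{itemize}
Finally let $\Omega_k$ be the union of $\Omega_{k-1}$ and the squares of $\F_k$. All the families are finite. They are empty for $k\le k_0$, so the construction does not depend on the choice of $k_0$. Rule (b) only serves to guarantee part (iii) of the next lemma.

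\begin{lemma}\label{stop}
\begin{itemize}
\item[(i)] $\E(W_k\id_{3Q})<\delta\,t_k^{-2}$ for all $k\in\Z$ and all $Q\in\D_k$.
\item[(ii)] The sets $S_P=3P\setminus\Omega_{k-1}$, where $P\in\M_k$ and $k\in\Z$, are pairwise disjoint, and $\E(V\id_{S_P})\ge\delta\,t_P^{-2}$.
\item[(iii)] The sets $F_Q=Q\setminus\Omega_{k-1}$, where $Q\in\F_k$ and $k\in\Z$, are pairwise disjoint, and $|F_Q|\ge|Q|/128$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $Q$ is not heavy, use $W_k\le W_{k-1}$. If $Q$ is heavy, then by maximality $3Q$ meets $3P$ for some $P\in\M_k$. Hence $3Q\subset7P\subset\Omega_k$ and $W_k\id_{3Q}=0$.

(ii) We have $S_P\subset\Omega_k\setminus\Omega_{k-1}$, and within one generation the squares $3P$ are disjoint. The inequality says that $P$ is heavy.

(iii) Disjointness follows from $F_Q\subset\Omega_k\setminus\Omega_{k-1}$. Since $Q\not\subset\Omega_{k-1}$, it contains a square $Q'\in\D_{k-1}$ with $Q'\not\subset\Omega_{k-1}$. Then $Q'\notin\F_{k-1}$ and $Q'\not\subset\Omega_{k-2}$, so (b) fails for $Q'$. Therefore
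\[
|Q'\cap\Omega_{k-1}|=|Q'\cap\Omega_{k-2}|<\tfrac12|Q'|,
\]
and $|F_Q|\ge\frac12|Q'|=|Q|/128$.
\end{proof}

\subsection{Gluing of ground states}
Call a real vector field $X$ \emph{admissible} if $X\in L^2_{loc}$ and $\dv X\in L^1_{loc}$, and put
\[
\Ri(X)=\dv X-|X|^2 .
\]
Expanding the square and integrating by parts, we obtain for $u\in C_0^\infty(\R^2)$
\begin{equation}\label{gsr}
\int_{\R^2}|\nabla_Au|^2\,dx=\int_{\R^2}|\nabla_Au+Xu|^2\,dx+\int_{\R^2}\Ri(X)\,|u|^2\,dx .
\end{equation}
If $(\eta_i)$ is a locally finite partition of unity by non-negative Lipschitz functions and the fields $X_i$ are admissible, then $\sum_i\eta_iX_i$ is admissible. By convexity of $|\cdot|^2$,
\begin{equation}\label{convex}
\Ri\Big(\sum_i\eta_iX_i\Big)\ \ge\ \sum_i\eta_i\,\Ri(X_i)-\sum_i|\nabla\eta_i|\,|X_i| .
\end{equation}

\begin{lemma}\label{onescale}
There is an absolute constant $c_1$ such that the following holds with $\eps=c_1|\log\delta|^{-1/2}$. For every $k$ there are an admissible field $X_k$ and a function $w_k\ge0$ such that $\Ri(X_k)\ge W_k-w_k$ and
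\[
\|X_k\|_{L^2(Q)}+t_k\|w_k\|_{L^2(Q)}\le\eps\qquad\text{for all }Q\in\D_k .
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $t_k=1$. For $Q\in\D_k$ let $\varphi_Q$ be the positive ground state of $-\Delta-W_k\id_{3Q}$, or $\varphi_Q=1$ if this potential vanishes. The field $Z_Q=-\nabla\log\varphi_Q$ is admissible. By Lemma \ref{stop}(i),
\[
\Ri(Z_Q)=-\Delta\varphi_Q/\varphi_Q\ \ge\ W_k\id_{3Q}-\delta .
\]
In particular $|Z_Q|^2\le\dv Z_Q+\delta$. We multiply this by $\chi^2$, where $\chi$ is real, Lipschitz and compactly supported, and integrate by parts. The Cauchy--Schwarz inequality then gives
\[
\int\chi^2|Z_Q|^2\le4\int|\nabla\chi|^2+2\delta\int\chi^2 .
\]
Let $r$ be the distance from the center of $Q$. Take $\chi=1$ for $r\le3$, $\chi=0$ for $r\ge3\delta^{-1/4}$, and $\chi$ affine in $\log r$ in between. We get
\[
\|Z_Q\|^2_{L^2(3Q)}\le\frac{32\pi}{|\log\delta|}+18\pi\sqrt\delta\le\frac c{|\log\delta|}.
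\]
Let $(\eta_Q)_{Q\in\D_k}$ be a partition of unity with $\eta_Q\ge0$, $\operatorname{supp}\eta_Q\subset3Q$ and $|\nabla\eta_Q|\le c$. By \eqref{convex}, the statement holds with
\[
X_k=\sum_Q\eta_QZ_Q,\qquad w_k=\delta+\sum_Q|\nabla\eta_Q|\,|Z_Q| .\qedhere
\]
\end{proof}

Now fix a top generation $K\in\Z$. Lowering $k_0$ if necessary, we assume that $k_0<K$. Put $\G_k=\F_k$ for $k<K$, and let $\G_K$ be the family of those squares of $\D_K$ on which $V$ does not vanish almost everywhere. Let $\G=\bigcup_{k\le K}\G_k$. For $Q\in\G_K$ we redefine $F_Q=Q$. By Lemma \ref{stop}(iii),
\begin{equation}\label{sparse}
F_Q\subset Q,\qquad|F_Q|\ge|Q|/128\quad(Q\in\G),\qquad\sum_{Q\in\G}\id_{F_Q}\le2 .
\end{equation}
For $k\le K$ let
\[
\theta_k(x)=\Big(1-t_k^{-1}\operatorname{dist}\big(x,{\textstyle\bigcup_{Q\in\G_k}}Q\big)\Big)_+ ,
\]
with $\theta_k=0$ if $\G_k$ is empty. Thus $|\nabla\theta_k|\le t_k^{-1}$, and $\theta_k$ and $\nabla\theta_k$ vanish almost everywhere outside $\bigcup_{Q\in\G_k}3Q$. We define admissible fields by downward recursion:
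\begin{equation}\label{rec}
Y_{K+1}=0,\qquad Y_k=\theta_kX_{k-1}+(1-\theta_k)Y_{k+1}\quad(k\le K),\qquad Y=Y_{k_0+1}.
\end{equation}
For $u\in C_0^\infty(\R^2)$ and $Q\in\G$ we write
\[
a_Q=\av{|u|^4}{7Q}^{1/4}.
\]
Only finitely many of these numbers are non-zero.

\begin{lemma}\label{glue}
For $k\le K$ and $Q\in\D_k$ we have
\begin{equation}\label{small}
\|X_{k-1}\|_{L^2(Q)}+\|Y_{k+1}\|_{L^2(Q)}\le c\,\eps .
\end{equation}
Moreover, for all $u\in C_0^\infty(\R^2)$,
\begin{equation}\label{lower}
q[u]\ \ge\ \int_{\R^2}|\nabla_Au+Yu|^2\,dx-c\,\eps\sum_{Q\in\G}a_Q^2 .
\end{equation}
\end{lemma}

\begin{proof}
The square $Q$ consists of $64$ squares of $\D_{k-1}$, so $\|X_{k-1}\|_{L^2(Q)}\le8\eps$. Let $k<l\le K$. Then $Q$ lies in a square of $\D_{l-1}$, whence $\|X_{l-1}\|_{L^2(Q)}\le\eps$. Also
\[
\sup_Q\theta_l+\sup_Q(1-\theta_l)\le1+\sqrt2\cdot8^{k-l}.
\]
By \eqref{rec} we therefore have
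\[
\max\{\eps,\|Y_l\|_{L^2(Q)}\}\le(1+\sqrt2\cdot8^{k-l})\max\{\eps,\|Y_{l+1}\|_{L^2(Q)}\}.
\]
The product of these factors over $l>k$ is bounded by an absolute constant, which proves \eqref{small}.

Next put
\[
e_k=\theta_kw_{k-1}+|\nabla\theta_k|\big(|X_{k-1}|+|Y_{k+1}|\big).
\]
We claim that
\begin{equation}\label{induction}
\Ri(Y_k)\ge W_{k-1}-\sum_{l=k}^Ke_l,\qquad k_0<k\le K .
\end{equation}
For $k=K$ this follows from \eqref{convex}, because $\theta_KW_{K-1}=W_{K-1}$ almost everywhere. Let $k<K$ and assume \eqref{induction} for $k+1$. Then \eqref{convex} gives
\[
\Ri(Y_k)\ge\theta_kW_{k-1}+(1-\theta_k)W_k-\sum_{l=k}^Ke_l .
\]
The functions $W_k$ and $W_{k-1}$ differ only on the squares of $\F_k$, where $\theta_k=1$. This proves \eqref{induction}.

Since $W_{k_0}=V$, we have $\Ri(Y)\ge V-\sum_ke_k$. The function $e_k$ vanishes almost everywhere outside $\bigcup_{Q\in\G_k}3Q$. By Lemma \ref{onescale} and \eqref{small}, $t_k\|e_k\|_{L^2(3Q)}\le c\,\eps$ for $Q\in\D_k$. Hence
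\[
\int e_k|u|^2\le\sum_{Q\in\G_k}\|e_k\|_{L^2(3Q)}\|u\|^2_{L^4(3Q)}\le c\,\eps\sum_{Q\in\G_k}a_Q^2,
\]
and \eqref{lower} follows from \eqref{gsr}.
\end{proof}

Note that $V$ appears in \eqref{lower} with its exact coupling constant. It remains to absorb the last term by the first.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Hardy inequalities}

We first show that one linear constraint gives a Poincar\'e inequality on a square, uniformly in the magnetic field. Bounds on higher eigenvalues which are uniform in the connection go back to Gallot and Meyer \cite{gm}. We need a version with exactly one constraint and with an exponent smaller than two.

\begin{lemma}\label{poincare}
For every square $R$ and every $A\in L^2(R,\R^2)$ there is a linear functional $\ell_R$ on $C^\infty(\overline R)$ such that
\[
\ell_R(u)=0\qquad\Longrightarrow\qquad\av{|u|}{R}\le c\,t_R\,\av{|\nabla_Au|^{4/3}}{R}^{3/4}.
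\]
\end{lemma}

\begin{proof}
By scaling we may assume that $|R|=1$. Write $\nu(u)=\|\nabla_Au\|_{L^{4/3}(R)}$, and let $\eta\in(0,1)$ be a small absolute constant. If $\nu(u)\ge\eta\|u\|_1$ for all $u$, take $\ell_R=0$.

Otherwise there is $v\in C^\infty(\overline R)$ with $\|v\|_1=1$ and $\nu(v)<\eta$. By \eqref{sp}, $\||v|-1\|_4\le c_0\eta$. Put $\ell_R(u)=\int_Ru\bar v$, and suppose that $\ell_R(u)=0$. Since
\[
\nabla(u\bar v)=\bar v\,\nabla_Au+u\,\overline{\nabla_Av},
\]
the usual Poincar\'e inequality in $L^1$ and H\"older's inequality give
\[
\|u\bar v\|_1\le c\,\nu(u)\|v\|_4+c\,\|u\|_4\,\nu(v)\le c\,\nu(u)+c\,\eta\|u\|_4 .
\]
Consequently
\[
\|u\|_1\le\|u\bar v\|_1+\|u\|_4\,\||v|-1\|_{4/3}\le c\,\nu(u)+c\,\eta\|u\|_4 ,
\]
with $c$ independent of $\eta$. By \eqref{sp} we have $\|u\|_4\le\|u\|_1+c_0\nu(u)$. The claim follows if $c\,\eta\le1/2$.
\end{proof}

We return to the setting of Section \ref{sect-partition}. We say that $u\in C_0^\infty(\R^2)$ is \emph{$K$-constrained} if $\ell_P(u)=0$ for all marked squares $P$ of generation smaller than $K$. We put
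\[
T(u)=\sum_{Q\in\G_K:\ \ell_Q(u)\ne0}\av{|u|}{Q}^2 .
\]
The following is a discrete Hardy inequality for the operator $\nabla_A+Y$. The way in which \eqref{sparse} is used in its proof is standard in the theory of sparse operators, see \cite{ln}.

\begin{lemma}\label{hardy}
If $\eps$ is smaller than a suitable absolute constant, then every $K$-constrained $u$ satisfies
\[
\sum_{Q\in\G}a_Q^2\ \le\ c\int_{\R^2}|\nabla_Au+Yu|^2\,dx+8\,T(u).
\]
\end{lemma}

\begin{proof}
For a function $h\ge0$ put $b_Q(h)=t_Q\av{h^{4/3}}{7Q}^{3/4}$, and abbreviate $b_Q=b_Q(|\nabla_Au|)$.

\smallskip
\noindent\emph{Step 1.} We show that
\begin{equation}\label{step1}
\sum_{Q\in\G}a_Q^2\le c\sum_{Q\in\G}b_Q^2+4\,T(u).
\end{equation}
By \eqref{sp} on the square $7Q$, for every $G\subset7Q$ with $|G|\ge\frac12|Q|$ we have
\begin{equation}\label{aq}
a_Q^2\le c\,b_Q^2+2\av{|u|}{G}^2 .
\end{equation}

Let first $k<K$, and let $Q\in\F_k$ satisfy (a). Then $7Q$ contains a square $P\in\M_k$. We take $G=P$, and Lemma \ref{poincare} gives $a_Q^2\le c\,b_Q^2$.

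If $Q\in\G_K$, we take $G=Q$. The last term in \eqref{aq} is then bounded by $c\,b_Q^2$ if $\ell_Q(u)=0$. Otherwise it contributes to $2T(u)$.

Finally let $k<K$, and let $Q\in\F_k$ satisfy (b). We take $G=Q\cap\Omega_{k-1}$. This set is the disjoint union of the maximal squares $Q'\in\G$ strictly contained in $Q$. Since $\av{|u|^2}{Q'}\le7a_{Q'}^2$ and $|Q'|\le|Q|/64$,
\[
2\av{|u|}{G}^2\le\frac4{|Q|}\sum_{Q'}|Q'|\,\av{|u|^2}{Q'}\le\frac{28}{64}\sum_{Q'}a_{Q'}^2 .
\]
A given $Q'$ occurs here for at most one $Q$, namely for the smallest square of $\G$ which strictly contains it. Summing over $Q$ and absorbing these terms on the left, we obtain \eqref{step1}.

\smallskip
\noindent\emph{Step 2.} Let $\sigma\ge0$. On $F_Q$ we have $\av{\sigma}{9Q}\le M\sigma$. Hence by \eqref{sparse},
\begin{equation}\label{carleson}
\sum_{Q\in\G}|Q|\,\av{\sigma}{9Q}^{3/2}\le c\int(M\sigma)^{3/2}\le c\int\sigma^{3/2}.
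\end{equation}
With $\sigma=h^{4/3}$ this yields
\begin{equation}\label{bh}
\sum_{Q\in\G}b_Q(h)^2\le c\int h^2 .
\end{equation}
We also need the dual estimate: for numbers $\beta_Q\ge0$,
\begin{equation}\label{dual}
\int\Big(\sum_{Q\in\G}\beta_Q\id_Q\Big)^{3/2}\le c\sum_{Q\in\G}\beta_Q^{3/2}|Q| .
\end{equation}
Indeed, for $0\le\psi\in L^3(\R^2)$ we have by \eqref{sparse}
\[
\sum_Q\beta_Q\int_Q\psi\le c\sum_Q\beta_Q\int_{F_Q}M\psi\le c\Big(\sum_Q\beta_Q^{3/2}|Q|\Big)^{2/3}\|\psi\|_3 .
\]

\smallskip
\noindent\emph{Step 3.} We show that
\begin{equation}\label{step3}
\sum_{Q\in\G}b_Q(|Yu|)^2\le c\,\eps^2\sum_{Q\in\G}a_Q^2 .
\end{equation}
Let $Q\in\G_k$. By \eqref{rec} and convexity,
\[
|Y|^{4/3}\le|Y_{k+1}|^{4/3}+\sum_{l\le k}\theta_l\,|X_{l-1}|^{4/3}.
\]
Therefore
\[
\int_{7Q}|Yu|^{4/3}\le\int_{7Q}|Y_{k+1}u|^{4/3}+\sum_{l\le k}\ \sum_{Q'\in\G_l:\ 3Q'\cap7Q\ne\emptyset}\ \int_{3Q'}|X_{l-1}u|^{4/3}.
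\]
All the squares $Q'$ in this sum lie in $9Q$. By H\"older's inequality and \eqref{small},
\[
\int_{3Q'}|X_{l-1}u|^{4/3}\le\|X_{l-1}\|_{L^2(3Q')}^{4/3}\,\|u\|_{L^4(7Q')}^{4/3}\le c\,\eps^{4/3}\,|Q'|\,\big(a_{Q'}/t_{Q'}\big)^{4/3}.
\]
The integral involving $Y_{k+1}$ obeys the same bound with $Q'=Q$. Thus
\[
\int_{7Q}|Yu|^{4/3}\le c\,\eps^{4/3}\int_{9Q}\sigma,\qquad\text{where}\quad\sigma=\sum_{Q'\in\G}\big(a_{Q'}/t_{Q'}\big)^{4/3}\id_{Q'} .
\]
It follows that $b_Q(|Yu|)^2\le c\,\eps^2|Q|\,\av{\sigma}{9Q}^{3/2}$. Now \eqref{carleson} and \eqref{dual} give \eqref{step3}.

\smallskip
To conclude, let $g=|\nabla_Au+Yu|$. Then $b_Q\le b_Q(g)+b_Q(|Yu|)$. By \eqref{step1}, \eqref{bh} and \eqref{step3},
\[
\sum_Qa_Q^2\le c\int g^2+c\,\eps^2\sum_Qa_Q^2+4\,T(u).
\]
The sum on the left is finite, so the lemma follows if $c\,\eps^2\le1/2$.
\end{proof}

\begin{proposition}\label{key}
There is an absolute constant $\delta\in(0,1/2)$ such that $q[u]\ge-T(u)$ for every $K\in\Z$ and every $K$-constrained $u$.
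\end{proposition}

\begin{proof}
By \eqref{lower} and Lemma \ref{hardy},
\[
q[u]\ge(1-c\,\eps)\int|\nabla_Au+Yu|^2-c\,\eps\,T(u).
\]
The constant $c$ is absolute. In particular it depends neither on $K$ nor on $k_0$. We choose $\delta$ so small that Lemma \ref{hardy} applies and $c\,\eps\le1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Proofs of the main results}

\subsection{Proof of Theorems \ref{main} and \ref{zero}}
We fix $\delta$ as in Proposition \ref{key} and put $C_0=1/\delta$.

\begin{proof}[Proof of Theorem \ref{main}]
Each generation contains finitely many marked squares, and their generations are bounded from below. We can therefore enumerate them as $P_1,P_2,\dots$ in order of non-decreasing generation. Put $S_j=S_{P_j}$. These sets do not depend on $A$.

Let $K$ be the generation of $P_j$. There are at most $j-1$ marked squares of smaller generation. Hence every $j$-dimensional subspace of $C_0^\infty(\R^2)$ contains a $K$-constrained function $u$ with $\|u\|_2=1$. By Proposition \ref{key} and the Cauchy--Schwarz inequality,
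\[
-q[u]\le T(u)\le\sum_{Q\in\D_K}\av{|u|^2}{Q}=t_K^{-2}.
\]
Thus \eqref{minmax} and Lemma \ref{stop}(ii) give
\[
E_j(A,V)\le t_K^{-2}\le\delta^{-1}\E(V\id_{S_j}).
\]
If there are only $J<\infty$ marked squares, the same argument shows that $E_{J+1}\le t_K^{-2}$ for every $K$. Then $E_j=0$ for $j>J$, and we put $S_j=\emptyset$ for these $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
After a translation and a dilation we may assume that $R=1$ and that $V$ vanishes outside $Q_0=[0,1)^2$. Take $K=0$, so that $\G_K\subset\{Q_0\}$. If $u$ is $0$-constrained and $\ell_{Q_0}(u)=0$, then $T(u)=0$ and hence $q[u]\ge0$. So $N(H_A-V,0)$ exceeds the number of marked squares of negative generation at most by one. By Lemma \ref{stop}(ii), each such square $P$ satisfies $C_0\,\E(V\id_{S_P})\ge1$.
\end{proof}

Corollary \ref{transfer} follows by applying its hypothesis to each $W=V\id_{S_j}$ and summing over $j$.

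\subsection{The one-bound-state problem}
The following facts are not new. In particular, the limit in (iii) corresponds to the asymptotics of Sobolev constants with large exponent, see \cite{rw,ba}. We include the short proof.

\begin{lemma}\label{one}
\begin{itemize}
\item[(i)] If $0\le W\le1$ and $\int W\le m\le1$, then $\E(W)\le c\,m^{-1}e^{-4\pi/m}$.
\item[(ii)] If $D$ is a disc of area $m$, then $\E(\id_D)\ge\frac\pi4\,m^{-1}e^{-4\pi/m}$.
\item[(iii)] $\lim_{\gamma\to0}\gamma L^{(1)}_\gamma=1/(4\pi e)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Green function $G_E(x)=\frac1{2\pi}K_0(\sqrt E\,|x|)$ of $-\Delta+E$ is radially decreasing and satisfies
\begin{equation}\label{green}
\frac1{4\pi}\log\frac1{E|x|^2}\le G_E(x)\le\frac1{4\pi}\log\Big(1+\frac c{E|x|^2}\Big).
\end{equation}
Let $W\ne0$ and $E=\E(W)$. The ground state satisfies $\varphi=G_E*(W\varphi)$, and it is bounded and positive. Hence
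\begin{equation}\label{schur}
1\le\|G_E*W\|_\infty .
\end{equation}

In case (i), the right side of \eqref{schur} is at most the integral of $G_E$ over the centered disc of area $m$. Since $Em\le1$, \eqref{green} gives $1\le\frac m{4\pi}\big(\log\frac1{Em}+c\big)$, which is (i).

In case (ii), the Birman--Schwinger operator at $E=\E(\id_D)$ has norm one. Testing it on $\id_D$ and using $|x-y|^2\le4m/\pi$ for $x,y\in D$, we get $1\ge\frac m{4\pi}\log\frac\pi{4Em}$, which is (ii).

Taking $m=4\pi\gamma$ in (ii) shows that $\liminf_{\gamma\to0}\gamma L^{(1)}_\gamma\ge1/(4\pi e)$. Conversely, let $s=(1+\gamma)/\gamma$. Then \eqref{schur}, H\"older's inequality and scaling give $L^{(1)}_\gamma\le\|G_1\|_s^{1+\gamma}$. By \eqref{green}, for $s\ge2$,
\[
\|G_1\|_s^s\le c\,(4\pi)^{-s}\,\Gamma(s+1)+c^s .
\]
Stirling's formula yields $\|G_1\|_s\le(1+o(1))\,s/(4\pi e)$ as $s\to\infty$. Since $s^\gamma\to1$, this proves (iii).
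\end{proof}

\subsection{Proof of Theorem \ref{thm-lt}}
By Theorem \ref{main} and \eqref{keller},
\[
\sum_jE_j(A,V)^\gamma\le C_0^\gamma\sum_j\E(V\id_{S_j})^\gamma\le C_0^\gamma L^{(1)}_\gamma\int_{\R^2}V^{1+\gamma}\,dx .
\]
This proves \eqref{eq-lt}. The remaining statements follow from Lemma \ref{one}(iii) and from $C_0^\gamma-1=O(\gamma)$. \qed

\subsection{Proof of Theorem \ref{thm-log}}
Put $m_j=\int_{S_j}V$, so that $\sum_jm_j\le m$.

(i) There is an $i\le j$ with $m_i\le m/j\le1$. Then $E_j\le E_i\le C_0\,\E(V\id_{S_i})$, and Lemma \ref{one}(i) applies.

For (ii) and (iii) we claim that, if $C$ is large enough,
\begin{equation}\label{claim}
0<E\le\min\{1,\ C_0\,\E(V\id_{S_j})\}\qquad\Longrightarrow\qquad\frac1{\Lambda(E)}\le\frac{m_j}{4\pi}.
\end{equation}
Let $y=4\pi/m_j$. If $m_j\ge1$, then $y\le4\pi\le\Lambda(E)$ as soon as $C\ge e^{4\pi}$. If $m_j\le1$, then Lemma \ref{one}(i) gives $E\le\frac12Cye^{-y}$ for $C$ large enough. Hence
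\[
\log(C/E)\ge y-\log y+\log2\ge y/2,
\]
and adding the logarithm of this inequality gives $\Lambda(E)\ge y$. This proves \eqref{claim}.

Since $E_j\le1$, statement (ii) follows from \eqref{eq-main} and \eqref{claim} with $E=E_j$. Statement (iii) follows from \eqref{eq-zero} and \eqref{claim} with $E=R^{-2}$. \qed

\subsection{Proof of Proposition \ref{sharp}}
Let $A=0$, and let $V$ be the characteristic function of $j$ disjoint discs of area $m/j$. We use translates of a cut-off one-disc ground state as trial functions. As the discs move apart, the limit inferior of $E_j$ is then at least the binding energy of one disc. By Lemma \ref{one}(ii), the bound (i) is therefore attained up to an absolute factor.

Next take one disc of area $m=4\pi/y$ and let $y\to\infty$. By Lemma \ref{one}(ii), for any fixed $C$ and $0\le\vartheta\le1$,
\[
\log(C/E_1)+\vartheta\log\log(C/E_1)\le y-(1-\vartheta)\log y+O(1).
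\]
For $\vartheta=1$ this shows that $1/4\pi$ is optimal in (ii). For $\vartheta<1$ the right side is eventually smaller than $y$, so the modified inequality fails.

Finally fix $j$ and $\kappa>1$. A square of side $R$ contains $j$ disjoint discs of radius $r_0=R/(3j)$. For large $R$, place at the center of each of them a circular well of depth one, radius $\rho$ and area $\pi\rho^2=4\pi\kappa/\log R^2$. Consider the function which equals $1$ on the well, vanishes at distance $r_0$ from its center and is harmonic in between. Its kinetic energy is $2\pi/\log(r_0/\rho)$, which is smaller than $\pi\rho^2$ for large $R$. Hence $N(-\Delta-V,0)\ge j$. On the other hand,
\[
\frac{\Lambda(R^{-2})}{4\pi}\int V\ \longrightarrow\ \kappa j\qquad\text{as }R\to\infty .
\]
Letting $j\to\infty$ and $\kappa\to1$ shows that $1/4\pi$ is optimal in (iii). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

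\end{document}
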